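\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\bar\sigma}

\title{On chaotic seas of area-preserving maps with homoclinic tangencies.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $C^\infty$ symplectic maps of a closed surface with a homoclinic tangency to a saddle $O$. We prove that every such map is a limit of open sets of maps for which the closure of the unstable manifold of $O$ has positive area and is the support of an ergodic component with nonzero Lyapunov exponents. In particular, this holds on an open and dense subset of every Newhouse region of $O$. The proof rests on a persistence theorem for ergodic components which does not require their orbits to be confined by invariant curves.
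\end{abstract}

\section{Introduction.}

This paper is about the size of the chaotic set produced by a homoclinic tangency of an area-preserving map (APM). We prove that, after a small perturbation and then for all nearby maps, the homoclinic tangle of the saddle has positive area.

In the dissipative case a tangency is known to create two kinds of observable dynamics: periodic sinks~\cite{N79} and strange attractors~\cite{BC,MV}. The conservative counterpart of the first is well developed. Newhouse~\cite{N77} found elliptic orbits near a tangency, and Delshams, M.~Gonchenko and S.~Gonchenko~\cite{DGG} described cascades of KAM-stable orbits and the conditions for their coexistence. Duarte~\cite{D99,D08} proved that conservative Newhouse regions exist, and S.~Gonchenko, Turaev and Shilnikov~\cite{GTS} showed that generic maps in these regions are universal.

The counterpart of a strange attractor should be the {\em chaotic sea}. In numerical pictures it surrounds the elliptic islands and cannot be told from the closure of the unstable manifold of the saddle. Whether this set has positive area is an old question, see~\cite[Section 1.5]{BT}. Three groups of results come closest to it.

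First, Downarowicz and Newhouse~\cite{DN} and, for APMs, Gorodetski~\cite{G} proved that tangencies generically give transitive sets of Hausdorff dimension two; see also~\cite{GK}. These results do not estimate the area.

Second, Berger and Turaev~\cite{BT} proved that any APM with an elliptic point can be $C^\infty$-approximated by maps with positive metric entropy. The entropy is carried by a small {\em stochastic island}, which is cut off from the rest of the phase space by unsplit separatrices. Thus the island is not a part of the sea of the original saddle, and the separatrices split under a general perturbation.

Third, the standard map has an ergodic component of positive area with nonzero exponents for all large values of the parameter. This was proved in a recent preprint of OpenAI~\cite{OAI} and made quantitative by Slijep\v cevi\'c~\cite{S}. Their proofs use the explicit form of the map and its strong expansion on nearly the whole torus.

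Our main result, Theorem~\ref{th:main}, answers the question on an open and dense subset of any Newhouse region, for the given saddle and with no assumption on its tangle other than the tangency. The difficulty is that orbits of the sea travel through the whole tangle, where a small perturbation cannot prescribe the dynamics. We therefore create a stochastic island next to the tangle, open its boundary, and show that the hyperbolicity survives the leak. The last step is a general fact, Theorem~\ref{th:pers}: any isolated finite collection of hyperbolic ergodic components of an APM can be made persistent by a small perturbation.

The scheme of Sections~\ref{sec:est} and~\ref{sec:pers} is taken from~\cite{OAI,S}. The shortfall of growth, the exclusion of cancellations at many matched scales, the product estimate and the quadratic inequality between mean shortfalls are all ideas of those papers. We add two things. A random high-frequency perturbation makes cancellations rare for an arbitrary map (Lemma~\ref{lm:pert}). A change of time makes a region of zero exponents negligible even when its area is large. All the estimates are proved here in the form we need. Our theorems concern open sets of $C^\infty$ maps. They say nothing about a prescribed family, such as the H\'enon family, and we do not claim that the sea fills its support up to zero area.

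The sections are arranged in the following way. In {\em Section}~\ref{sec:stat} we state the results. {\em Section}~\ref{sec:prel} contains the geometric constructions, and {\em Section}~\ref{sec:est} the two main estimates. In {\em Section}~\ref{sec:pers} we prove the persistence theorem, and in {\em Section}~\ref{sec:tang} we apply it to homoclinic tangencies. The proof of Lemma~\ref{lm:pert} is given in {\em Section}~\ref{sec:pert}.

\section{Statement of the problem and main results.}\label{sec:stat}

Let $M$ be a closed surface with an area form $\omega$, and let $m$ be the area, $m(M)=1$. Denote by $\D$ the space of $C^\infty$ diffeomorphisms preserving $\omega$, with the $C^\infty$ topology. A {\em saddle} is a hyperbolic periodic orbit; we keep the same letter for its continuation. For $f\in\D$ put
$$
\chi_f(x)=\lim_{n\to\infty}\frac1n\log\|Df^n(x)\|,\qquad \mathcal P(f)=\{\chi_f>0\}.
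$$
Almost every $x\in\mathcal P(f)$ has Pesin stable and unstable manifolds $W^s(x)$ and $W^u(x)$.

\begin{df}
For a saddle $O$, let $S(O,f)$ be the set of $x\in\mathcal P(f)$ such that $W^s(x)$ has a transverse intersection with $W^u(O)$ and $W^u(x)$ has a transverse intersection with $W^s(O)$. If $m(S(O,f))>0$, we call this set the {\em sea} of $O$.
\end{df}

We use the following known facts~\cite{P,K,RRTU1,RRTU2,BCS}.
\begin{itemize}
\item[{\bf P1.}] A sea is an ergodic component of $m$, and $f$ is Bernoulli on it up to a cyclic permutation of finitely many pieces. Up to a null set, $\mathcal P(f)$ is an at most countable union of seas. Homoclinically related saddles have the same sea.
\item[{\bf P2.}] For almost every $x$ in the sea of $O$, the local manifolds of $x$ are $C^1$-limits, from both sides, of arcs of $W^s(O)$ and $W^u(O)$, respectively. Hence $x$ lies inside arbitrarily small {\em quadrilaterals of $O$}, i.e., discs bounded by two arcs of $W^s(O)$ and two arcs of $W^u(O)$ which meet transversely.
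\item[{\bf P3.}] The support of the sea of $O$ equals $\overline{W^u(O)}$, $\overline{W^s(O)}$ and the homoclinic class of $O$.
\end{itemize}
For P3, note that the support lies in the homoclinic class by P2. Conversely, it contains $W^u(x)$ for almost every $x$, since the conditional densities are positive~\cite{LY}, and the iterates of $W^u(x)$ accumulate on $W^u(O)$.

Consider a map $f_0\in\D$ with the following properties.
\begin{itemize}
\item[{\bf A.}] $f_0$ has a saddle $O$.
\item[{\bf B.}] $W^s(O)$ and $W^u(O)$ are tangent, to any order, along a homoclinic orbit.
\end{itemize}

\begin{theorem}\label{th:main}{\bf [On the sea of a homoclinic tangency]}\\
If $f_0$ satisfies {\bf A} and {\bf B}, then every neighbourhood of $f_0$ in $\D$ contains a nonempty open set of maps for which $O$ has a sea. For these maps $\overline{W^u(O)}=\overline{W^s(O)}$ has positive area and is the support of an ergodic component of the area with nonzero Lyapunov exponents.
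\end{theorem}

Condition {\bf B} allows a separatrix loop, so the theorem applies to stochastic layers of integrable maps. A {\em Newhouse region of $O$} is an open subset of $\D$ on which $O$ persists and in which maps with a homoclinic tangency to $O$ are dense.

\begin{cor}
{\rm 1)} In any Newhouse region of $O$, the saddle $O$ has a sea for an open and dense set of maps.

{\rm 2)} For a residual set of $f\in\D$, each saddle either has a sea or has no homoclinic tangency for any map close to $f$.
\end{cor}

\begin{proof}
Take an open set on which a saddle persists. By Theorem~\ref{th:main}, the maps near which it always has a sea, together with the maps near which it never has a tangency, form an open and dense subset. This gives 1). Countably many such open sets account for all saddles of all maps, which gives 2).
\end{proof}

\begin{df}\label{df:isol}
Let $S$ be a union of finitely many seas of $f_0$. We call $S$ {\em isolated} if for every $\eta>0$ there is an open set $V$ with $m(S\setminus V)<\eta$ such that, for all $f$ close to $f_0$, the set $\bigcup_{n\in\mathbb Z}f^n(V)$ meets $\mathcal P(f_0)\setminus S$ in area less than $\eta$.
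\end{df}

The definition does not restrict the passage of orbits into the region of zero exponents. In particular, if $f_0$ has only finitely many seas, their union is isolated.

\begin{theorem}\label{th:pers}{\bf [On the persistence of seas]}\\
Let $f_0\in\D$ be any map, let $S=S(O_1,f_0)\cup\dots\cup S(O_p,f_0)$ be an isolated union of seas, and let $L$ be a compact set of zero area. Then for any $\eta_0>0$ there is $f_1\in\D$, arbitrarily close to $f_0$ and equal to $f_0$ near $L$, such that
$$
m\bigl(S(O_i,f_0)\setminus S(O_i,f)\bigr)<\eta_0,\qquad i=1,\dots,p,
$$
for all $f$ in a neighbourhood of $f_1$.
\end{theorem}

\section{Preliminary geometric constructions.}\label{sec:prel}

\subsection{Finite-time stable curves.}

Fix a finite Darboux atlas and a Riemannian metric with area form $\omega$. Put $a_j(x)=\|Df^j(x)\|$, and let $e_j(x)$ be a unit vector most contracted by $Df^j(x)$; this field is used as in~\cite{BC}. Angles are angles between lines. We call $x$ {\em $(K,n)$-regular} if
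$$
\sum_{j=0}^n a_j(x)^{-1/20}\le K,\qquad a_j(x)\le K a_i(x)^{21/20}\quad(0\le j\le i\le n).
$$

\begin{lm}\label{lm:reg}
There is $K'$, depending only on $K$ and the $C^2$-norm of $f$, with the following property. Let $x$ be $(K,n)$-regular and $a_n(x)\ge K'$. Then the integral curve $\gamma_x(s)$ of $e_n$ through $x$ is defined for $|s|\le1/K'$, and at each point $y$ within distance $a_n(x)^{-4/3}/K'$ of this curve we have, for $j\le n$,
$$
\frac12\le\frac{a_j(y)}{a_j(x)}\le2,\quad \angle(e_j,e_n)\le K'a_j^{-9/5},\quad |Df^je_n|\le K'a_j^{-4/5},\quad|\nabla e_n|\le K'.
$$
\end{lm}

\begin{proof}
We write $\lesssim$ for inequalities up to a factor depending on $K$ and the $C^2$-norm. Take a point $y$ where the first estimate holds for all $j\le n$; it is $(8K,n)$-regular. Since $a_j\sin\angle(e_j,e_{j+1})\le|Df^je_{j+1}|\lesssim a_j^{-1}$, for $j\le i\le n$ we get
$$
\angle(e_j,e_i)\lesssim\sum_{l=j}^na_l^{-2}\lesssim a_j^{-9/5},\qquad|Df^je_i|\lesssim a_j^{-4/5}.
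$$
Let $A=Df^i$ and $Z=A^{-1}\nabla_\zeta A$, where $|\zeta|=1$. The chain rule and the invariance of $\omega$ give
$$
|\omega(v,Zv')|\lesssim\sum_{j<i}|Df^j\zeta|\,|Df^jv|\,|Df^jv'|.
$$
Differentiating the eigenvalue problem for $A^*A$, we find $|\partial_\zeta\log a_i|\le|\omega(e_i,Ze_i^\perp)|$ and, if $a_i\ge2$,
$$
|\nabla_\zeta e_i|\le2|\omega(e_i,Ze_i)|+2a_i^{-4}|\omega(e_i^\perp,Ze_i^\perp)|.
$$
Hence $|\nabla e_n|\lesssim\sum a_j^{-3/5}+a_n^{-4}\sum a_j^3\lesssim1$. The derivative of $\log a_i$ is $\lesssim\sum a_j^{-3/5}\lesssim1$ along $e_n$, and $\lesssim\sum a_j^{6/5}\lesssim a_n^{4/3}$ in any direction. By continuity, for large $K'$ the first estimate cannot fail on $\gamma_x$ or within the stated distance of it.
\end{proof}

We shall also use an elementary bound. If $\|A_j\|\le e^{w_j}$, $w_j\ge0$, and $\sum\|A'_j-A_j\|\le1$, then
\begin{equation}\label{eq:crude}
\|A'_n\cdots A'_1-A_n\cdots A_1\|\le2e^{w_1+\dots+w_n}\sum\|A'_j-A_j\|.
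\end{equation}

\subsection{A change of time.}\label{sec:time}

In the rest of this section and in Sections~\ref{sec:est},~\ref{sec:pers} and~\ref{sec:pert}, we take $f_0$, $S$ and $L$ as in Theorem~\ref{th:pers}. Put $\chi=\chi_{f_0}$ and $\bar w=1+\max\log\|Df_0\|$. Let $2\chi_0$ be the least of the exponents of the seas in $S$.

By the Oseledets theorem there are $K_0$ and a set $\Lambda_0\subset S$, containing more than $3/4$ of each sea of $S$, with the following properties. Both for $f_0$ and for $f_0^{-1}$, the points of $\Lambda_0$ are $(K_0,n)$-regular for all $n$ and satisfy $a_j\ge e^{\chi_0j}/K_0$. The angle between the Oseledets directions on $\Lambda_0$ is at least $1/K_0$.

The constants $K_0,K_1,\dots$ will depend only on $f_0$ and $S$. The next constructions depend on a small number $\eta'>0$, to be fixed in Section~\ref{sec:end}. The letter $C$ denotes constants which may depend on these constructions. The map $f$ is always as close to $f_0$ as they require.

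For $N$ a power of two, consider the Lipschitz function
$$
w(x)=\frac1N\Bigl(1+\max_\pm\log\|Df_0^{\pm N}(x)\|\Bigr),\qquad\frac1N\le w\le\bar w .
$$
Fix $N$ so large that $\|w-\chi\|_{L^1}<\eta'$ and $e^{\chi_0N/2}>4K_0$.

There is a smooth metric $g$ with area form $\omega$ in which $\log\|Df_0(x)\|\le w(x)-1/N$. This is the midpoint construction of~\cite{B}. The inner products with a given area form make up a hyperbolic plane. If $g'$ is the pointwise midpoint of $g$ and $h^*g$, then $\mathrm{dist}(g',h^*g')\le\frac12\mathrm{dist}(g,(h^2)^*g)$. We apply this with $h=f_0^{N/2},f_0^{N/4},\dots,f_0$. It follows that $\|Df(x)\|_g\le e^{w(x)}$ for $f$ close to $f_0$.

Consider the suspension flow over $f$ with roof $w$. Its points are $\xi=(x,u)$, $0\le u<w(x)$, and it preserves the measure $\hat m=dm\,du$. Denote by $W_j=W_j(x)$, $j\in\mathbb Z$, the time from $(x,0)$ to $(f^jx,0)$. Over $(x,u)$ we put the plane $T_xM$, with the inner product lying at the fraction $u/w(x)$ of the geodesic from $g$ to $f^*g$. Then $Df$ defines, along the orbit of $\xi$, symplectic linear maps $A(t,t')$ from the plane at time $t$ to the plane at time $t'$, and
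$$
\|A(t,t')\|=\|A(t',t)\|\le e^{|t-t'|}.
$$
Since $W_{j+1}-W_j\ge1/N$, sums of exponentials of $W_j$ are estimated as geometric series.

Take $V$ from Definition~\ref{df:isol} for $\eta'$, and put $X=\bigcup_n f^n(V)$. {\em The symbol $\E$ denotes the $\hat m$-integral over the suspension $\hat X$ of $X$.} It is invariant under time shifts, and $\E1\le\bar w$. Choose a compact set $\Lambda\subset\Lambda_0\cap V$ containing more than half of each sea of $S$. Choose an open set $G$, with $\Lambda\subset G\subset V$, so small that the following holds.
\begin{itemize}
\item[{\bf G.}] Let $\xi=(x,u)$, $x\in G$, and let $\|A(0,t)\|\ge e^{0.99|t|}$ on $[-t_-,t_+]$, with $t_\pm$ large. Let $n_\pm$ be the first integers with $|W_{\pm n_\pm}|\ge t_\pm$. Then $x$ is $(10K_0,n_\pm)$-regular for $f^{\pm1}$, we have $\|Df^{\pm N}(x)\|\ge\frac23e^{\chi_0N}/K_0$, and the most contracted directions of $Df^{n_+}(x)$ and $Df^{-n_-}(x)$ make an angle of at least $1/(2K_0)$.
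\end{itemize}
Indeed, $C^{-1}e^{0.99W_j}\le a_j\le Ce^{W_j}$, and this gives the regularity conditions beyond some fixed time $N_1$. Up to the time $N_1$ they follow by continuity from those on $\Lambda$. The angle is then controlled by the second estimate of Lemma~\ref{lm:reg} with $j=N_1$.

By the ergodic theorem there are $N_2$ and a compact subset of $S\setminus L$, of area greater than $m(S)-\eta'$, whose points visit $\Lambda$ at least $N_2/2$ times in $N_2$ iterations of $f_0$. Let $b:M\to[0,1]$ be a Lipschitz function equal to $0$ on this set and to $1$ outside a small neighbourhood of it. Then $b=1$ near $L$, and
\begin{equation}\label{eq:b}
b(x)<1\ \Longrightarrow\ f^jx\in G\ \text{ for at least $N_2/2$ values }0\le j<N_2 .
\end{equation}
In particular, $\{b<1\}\subset X$.

\subsection{The shortfall.}

For a time interval $I=[t,t']$ define the {\em shortfall} and its rate,
$$
\sigma(I)=\sigma(t,t')=t'-t-\log\|A(t,t')\|+\int_t^{t'}b,\qquad s(I)=\frac{\sigma(I)}{|I|}\in[0,2].
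$$
Both are functions of $\xi$, and $s\ge1$ outside $\hat X$. The shortfall is $3$-Lipschitz in each endpoint. It is superadditive, because for $t_1<t<t_2$ the {\em loss}
$$
\Delta(t_1,t,t_2)=\sigma(t_1,t_2)-\sigma(t_1,t)-\sigma(t,t_2)=\log\frac{\|A(t,t_1)\|\,\|A(t,t_2)\|}{\|A(t_1,t_2)\|}
$$
is nonnegative. Let $\theta$ be the angle between the most contracted directions of $A(t,t_1)$ and $A(t,t_2)$. Write $A(t_1,t_2)=A(t,t_2)A(t,t_1)^{-1}$ in the singular bases of the two factors. If $t_2-t$ and $t-t_1$ are at most $R$, we obtain
\begin{equation}\label{eq:angle}
\sin\theta\le e^{-\Delta(t_1,t,t_2)},\qquad\|A(t_1,t_2)\|\le e^{2R}\sin\theta+3e^R .
\end{equation}
Any finite family of intervals has a subfamily with the same union and multiplicity at most two. Therefore
\begin{equation}\label{eq:cover}
\Bigl|\bigcup\{I'\subset I:\ \sigma(I')>c|I'|\}\Bigr|\le2\sigma(I)/c,
\end{equation}
and the same holds for the increments of any monotone function.

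\begin{lm}\label{lm:junction}
Let $R$ exceed some absolute constant. If $\sigma(t-u,t+u)\le u/50$ for all $u\in[R,h]$, then $\Delta(t-h,t,t+h)\le2R$.
\end{lm}

\begin{proof}
For $h\le R$ this is trivial, so let $h>R$. We have $\|A(t,t\pm u)\|\ge e^{0.98u}$. As in Lemma~\ref{lm:reg}, the most contracted directions therefore turn by $O(e^{-1.96R})$ when $u$ runs from $R$ to $h$. Since $\|A(t-R,t+R)\|\ge e^{1.98R}$, the second inequality in~(\ref{eq:angle}) gives $\sin\theta\ge\frac12e^{-0.02R}$ at $u=R$. Hence $\sin\theta\ge e^{-R}$ at $u=h$, and the first inequality applies.
\end{proof}

\section{Two estimates for the shortfall.}\label{sec:est}

\subsection{The main perturbation lemma.}

Fix $r\ge3$ so that all neighbourhoods of $f_0$ used so far, including the one prescribed in Theorem~\ref{th:pers}, contain a $C^r$-ball. For a large integer $\ell$ put
$$
\eps=e^{-\ell},\qquad\alpha=\frac1{10r},\qquad\rho=\eps^\alpha,\qquad d=2000r .
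$$
The constants $C$ may depend on $r$ but not on $\ell$, and $o(1)$ refers to $\ell\to\infty$.

Given $C_0$, a vector $v\in T_yM$ is called {\em forward contracting} if $C_0^{-1}\le|v|\le C_0$ and
$$
|Df^jv|\le C_0e^{-0.99W_j},\qquad\int_0^{W_j}b\le\frac{W_j}{100}+C_0\qquad\text{for }0\le W_j(y)\le\ell .
$$
{\em Backward contracting} vectors are defined in the same way with $j\le0$.

\begin{df}
A {\em test} consists of two curves $\gamma^\pm:[-1,1]\to M$ and a family of symplectic linear maps $\Theta(s):T_{\gamma^-(s)}M\to T_{\gamma^+(s)}M$. Each curve lies in one chart, its derivatives of orders $1,\dots,d$ are bounded by $C_0\rho$, and the matrix of $\Theta$ has $C^d$-norm at most $1/\rho$.

A parameter $s$ is {\em matching} if $\|\Theta(s)\|\le C_0$ and there is a backward contracting vector $v$ at $\gamma^-(s)$ such that $\Theta(s)v$ is forward contracting and $|\omega(\dot\gamma^+(s),\Theta(s)v)|\ge\rho/C_0$.
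\end{df}

The next lemma says that no smooth identification can take the unstable directions along one curve to the stable directions along another. It is related in spirit to the non-integrability condition of Tsujii~\cite{Ts}.

\begin{lm}\label{lm:pert}{\sf [The main perturbation lemma]}\\
For any $C_0$ and all large $\ell$ there is a smooth function $H$ with the following properties. It is supported in $\{b<1\}$, and $\|D^lH\|\le C\eps\rho^{2-l}$ for $l\le d+2$, with $C$ independent of $C_0$. Let $\varphi_H$ be its Hamiltonian time-one map and $f_1=f_0\circ\varphi_H$. If $f$ is $\eps^2$-close to $f_1$ in $C^{d+1}$, then, for every test, the $\eps^2$-neighbourhood in $[-1,1]$ of the set of matching parameters has length at most $\rho^{0.04}$.
\end{lm}

The proof is given in Section~\ref{sec:pert}. {\em In Sections~\ref{sec:est} and~\ref{sec:pers}, $f$ is any map $\eps^2$-close to $f_1$ in $C^{d+1}$.} The value of $C_0$ is determined in the next proof. Note that $f\to f_0$ in $C^r$ as $\ell\to\infty$, and that
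\begin{equation}\label{eq:fder}
\|D^lf\|\le C\rho^{1-l},\qquad1\le l\le d+1 .
\end{equation}

\subsection{Cancellations are rare.}

Put $\delta=10^{-5}$. We call $x$ {\em $k$-critical} if, for $\xi=(x,0)$, we have $\int_{-k}^kb\le2\delta k$ and there is a unit vector $v$ with $|A(0,\pm k)v|\le e^{-(1-2\delta)k}$.

\begin{lm}\label{lm:crit}
For large $\ell$ and all $k\ge10\ell$, the set of $k$-critical points has area at most $e^{-\alpha k/1000}$.
\end{lm}

\begin{proof}
In a chart, $v$ makes a definite angle with one of the coordinate directions. By the Fubini theorem it suffices to estimate, on a coordinate segment with unit tangent $u$, the length of the set $Z$ of $k$-critical points with $|\omega(u,v)|\ge1/C$.

{\bf 1.} {\em Good levels.} For $x\in Z$ the functions
$$
p(t)=|t|+\log|A(0,t)v|+\Bigl|\int_0^tb\Bigr|,\qquad q(t)=|t|-\log|A(0,t)u|
$$
vanish at $0$ and do not decrease as $t$ moves away from $0$. Since $\omega(u,v)$ is preserved, $p+q\le7\delta k$ on $[-k,k]$. Call $t\in(0,k)$ {\em good} if
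$$
|(p+q)(t')-(p+q)(t)|\le|t'-t|/100\qquad\text{for all }t'\in[0,k],
$$
and similarly for $t<0$. By~(\ref{eq:cover}), the other times have length at most $1400\delta k$ on each side.

Call an integer $h\in[k/4,k/2]$ a {\em good level} if there are good times $t^-<0<t^+$ with $\bigl|\log|A(0,t^\pm)u|-h\bigr|\le1$. Then $|t^\pm|\le0.6k$. The function $\log|A(0,t)u|$ is $1$-Lipschitz, so at most $2800\delta k$ levels are not good, and at least $k/8$ are good. Hence some residue class modulo $2\ell$ contains a set $\Pi$ of at least $k/(16\ell)$ good levels. There are at most $2\ell\cdot2^{k/\ell}$ possible sets $\Pi$. Let $Z_\Pi$ be the set of $x\in Z$ for which all $h\in\Pi$ are good.

We claim the following, for a small constant $\vartheta>0$. {\em If $h\in\Pi$ and $I$ is a subinterval of the segment of length $\vartheta\rho e^{-h}$, then $Z_\Pi\cap I$ is covered by intervals of length $\eps^2|I|$ whose total length is at most $C\rho^{0.04}|I|$.} Since $\eps^2=e^{-2\ell}$, the claim can be applied to the levels of $\Pi$ one after another. It gives
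$$
|Z|\le C\ell\,2^{k/\ell}\bigl(C\rho^{0.04}\bigr)^{k/(16\ell)},
$$
and the lemma follows. It remains to prove the claim.

{\bf 2.} {\em Construction of a test.} Take $x\in Z_\Pi\cap I$. Let $i^\pm$ be the iterations which correspond to its times $t^\pm$. Parametrize the segment linearly by $\gamma_0(s)$, $|s|\le1$, with $\gamma_0(0)=x$ and speed $|I|$, and put $\gamma_j=f^j\circ\gamma_0$. In this step we magnify all charts by $1/\rho$. By~(\ref{eq:fder}), the derivatives of $f$ up to order $d+1$ are then bounded by $C$.

For $0\le j\le i^+$ put $D_j=W_{i^+}-W_j$. As $t^+$ is good,
$$
C^{-1}\vartheta e^{-D_j}\le|\dot\gamma_j(0)|\le C\vartheta e^{-0.99D_j}.
$$
Consider the largest interval around $s=0$ on which $|\dot\gamma_j(s)|\le2|\dot\gamma_j(0)|$ for all these $j$. The lengths of the corresponding curves have bounded sum, so the times $W_j$ vary by $O(1)$ on this interval. There we have
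\begin{equation}\label{eq:jets}
|\gamma_j^{(l)}|\le C\bigl(\vartheta e^{-0.99D_j}\bigr)^l,\qquad1\le l\le d+1 .
\end{equation}
This follows by induction on $l$. For $l\ge2$ we have $\gamma_0^{(l)}=0$ and $\gamma^{(l)}_{i+1}=Df\,\gamma_i^{(l)}+R_i$, where $R_i$ consists of products of lower derivatives of total order $l$. Thus $|\gamma_j^{(l)}|\le C\sum_{i<j}e^{D_i-D_j}(\vartheta e^{-0.99D_i})^l$, which gives~(\ref{eq:jets}).

For small $\vartheta$, the case $l=2$ yields $|\dot\gamma_j(s)-\dot\gamma_j(0)|\le\frac12|\dot\gamma_j(0)|$. Hence all this holds on $[-1,1]$. We fix such a $\vartheta$. The same estimates hold for $i^-\le j\le0$, with $D_j=W_j-W_{i^-}$.

Let $\dot\gamma_j^*$ be the vector orthogonal to $\dot\gamma_j$ in the chart with $\omega(\dot\gamma_j,\dot\gamma_j^*)=1$. Then
$$
Df\,\dot\gamma_j=\dot\gamma_{j+1},\qquad Df\,\dot\gamma_j^*=\dot\gamma_{j+1}^*+\phi_j\dot\gamma_{j+1},
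$$
where $\phi_j$ is a smooth function of $(\gamma_j,\dot\gamma_j)$, homogeneous of degree $-2$ in $\dot\gamma_j$. By~(\ref{eq:jets}), $|\gamma_j^{(l+1)}|/|\dot\gamma_j|\le Ce^{-0.98lD_j}$, and so $|\phi_j^{(l)}|\le Ce^{(2-0.98l)D_j}$. For $l\ge3$ these bounds are summable in $j$.

Put $\gamma^\pm=\gamma_{i^\pm}$ and $\Theta(s)=Df^{i^+-i^-}(\gamma^-(s))$. In the frames $(\dot\gamma,\dot\gamma^*)$ the map $\Theta$ is the shear with coefficient $P=\sum_{i^-\le j<i^+}\phi_j$, and $|P^{(l)}|\le C$ for $3\le l\le d$.

{\bf 3.} {\em Points of $Z_\Pi$ are matching.} Let $x'=\gamma_0(s)\in Z_\Pi$, with vector $v'$. At the iteration $i^+$ the logarithm of the length of the image of $u$ equals $h+O(1)$. The same is true at a good time of $x'$. By the definition of a good time, these two times differ by $O(1)$.

During ten units of time after a good time, the image of $u$ grows at least by the factor $e^{9.9}$, while that of $v'$ shrinks by at least this factor. So these images make a definite angle at the good time, and the product of their lengths is of order one. Therefore, for a suitable $C_0$, the vector $v^+=e^hDf^{i^+}v'$ is forward contracting and $|\omega(\dot\gamma^+,v^+)|\ge\rho/C_0$ in the original charts. Similarly, $v^-=e^hDf^{i^-}v'$ is backward contracting and uniformly transverse to $\dot\gamma^-$. As $\Theta(s)$ takes $(\dot\gamma^-,v^-)$ to $(\dot\gamma^+,v^+)$, we also get $\|\Theta(s)\|\le C_0$. We take $C_0$ large enough to cover~(\ref{eq:jets}) as well.

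If $\max|P|\le\rho^{-1/2}$, then $(\gamma^-,\gamma^+,\Theta)$ is a test, and the claim follows from Lemma~\ref{lm:pert}. Otherwise $P$ differs by $O(1)$ from a quadratic polynomial of size at least $\frac12\rho^{-1/2}$. Then the condition $\|\Theta(s)\|\le C_0$ confines $s$ to two intervals of total length $O(\rho^{1/4})$, and the claim holds again.
\end{proof}

Put $B=1+2/\delta$. For a small $\nu>0$, to be fixed independently of $\eta'$ and $\ell$, let
$$
n_j=2^j\lceil40/\nu\rceil\ell,\qquad j\ge0 .
$$
We say that $\xi$ is {\em tame} if, for every $j$ and all $t_1<t<t_2$ in $[-25Bn_j,25Bn_j]$,
\begin{equation}\label{eq:glue}
\sigma(t_1,t_2)\le B\bigl(\sigma(t_1,t)+\sigma(t,t_2)\bigr)+\nu n_j .
\end{equation}

\begin{lm}\label{lm:tame}
The set of points which are not tame has measure $o(1)$.
\end{lm}

\begin{proof}
Put $\sigma_0=\sigma(t_1,t)+\sigma(t,t_2)$ and $k=\lceil\max(\sigma_0/\delta,\nu n_j/4)\rceil\ge10\ell$. If~(\ref{eq:glue}) fails, then $\Delta(t_1,t,t_2)\ge2k$, and so both intervals have length at least $k$. Let $v$ be the most contracted direction of $A(t,t_2)$. Then $|A(t,t+k)v|\le e^{-k+\sigma_0}$. By~(\ref{eq:angle}) we also have $|A(t,t-k)v|\le e^{-k+\sigma_0}+e^{-k}$. Hence the base point at time $t$ is $k$-critical. By Lemma~\ref{lm:crit}, the measure in question is at most
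$$
\sum_j(50Bn_j+\bar w)\sum_{k\ge\nu n_j/4}e^{-\alpha k/1000}=o(1).
$$
\end{proof}

\subsection{The product estimate.}

In the next lemma it is essential that $\delta_1$ and $K_1$ do not depend on $N$.

\begin{lm}\label{lm:prod}
There are $\delta_1\in(0,1/10)$ and $K_1$, depending only on $f_0$ and $S$, with the following property. Let $I_-$ and $I_+$ be intervals of large length $n$, separated by a gap of length at least $n$, and let $\hat I$ be their convex hull. Let $F_\pm:[0,2]\to[0,1]$ be Lipschitz functions vanishing on $[1,2]$. Then
$$
\E\bigl[\mathbf 1_{\{\sigma(\hat I)\le\delta_1n\}}F_-(s(I_-))F_+(s(I_+))\bigr]\le K_1\,\E F_-(s(I_-))\;\E F_+(s(I_+))+C/n,
$$
where $C$ also depends on the Lipschitz constants.
\end{lm}

\begin{proof}
{\bf 1.} Let $I_-$ precede $I_+$, and let $I_0$ be the middle third of an interval of length $n$ in the gap. Suppose that $\sigma(\hat I)\le\delta_1n$. Then at least $n/(5\bar w)$ iterates during $I_0$ have $b<1$. By~(\ref{eq:b}), at least $n/(10\bar w)-N_2$ iterates during $I_0$ lie in $G$. Since $w\ge\chi_0/2$ on $G$, they occupy a time of at least $c_0n$, where $c_0=\chi_0/(30\bar w)$.

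Call $t\in I_0$ {\em suitable} if the base point at time $t$ lies in $G$ and every subinterval of $\hat I$ with an end at $t$ has $s\le1/100$. Take $\delta_1=c_0/400$. By~(\ref{eq:cover}), the suitable times have length at least $c_0n/2$. So, at the cost of a factor $1/c_0$, we may add the condition that a fixed time is suitable. We shift this time to $0$ and write $\hat I=[-t_-,t_+]$.

{\bf 2.} Let $\xi=(x,u)$ satisfy these conditions. Property {\bf G} and Lemma~\ref{lm:reg}, for $f$ and $f^{-1}$, give curves $\gamma_x^\pm$, with $K'$ independent of $N$. Put $h_\pm=e^{-3t_\pm/2}$. Since $C^{-1}e^{0.99t_+}\le a_{n_+}\le Ce^{t_+}$, we have
\begin{equation}\label{eq:width}
a_{n_+}^{-9/5}\ll h_+\ll a_{n_+}^{-4/3}.
\end{equation}
If $y$ is within $h_+$ of $\gamma_x^+$, then $\mathrm{dist}(f^jx,f^jy)\le C(a_j^{-4/5}+a_jh_+)$ for $j\le n_+$. The sum of these distances is $O(1)$, and their sum over the iterations in $I_+$ is $O(e^{-n/4})$. So the times $W_j$ and the integrals of $b$ for $x$ and $y$ differ by $O(1)$. By~(\ref{eq:crude}) and $\sigma(I_+)\le n/10$, the same is true for the logarithms of the norms over $I_+$.

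Consequently, $F_+(s(I_+))$ changes by at most $C/n$ when $\xi$ is replaced by any point over $y$. Also $w(y)\ge\chi_0/2$, because $a_N(y)\ge a_N(x)/2$. The same holds in the past.

{\bf 3.} For $c_\pm>C/n$, let $Z$ be the set of base points $x$ of those $\xi$ as above for which $F_\pm(s(I_\pm))>c_\pm$. Put $m_\pm=\hat m\{F_\pm(s(I_\pm))>c_\pm-C/n\}$; these two sets lie in $\hat X$. Fix $\rho_0$ small in terms of $K_0$ and $K'$.

Choose a maximal family of points $x_i\in Z$ such that the $h_+$-neighbourhoods of the arcs $\gamma^+_{x_i}[-\rho_0,\rho_0]$ are disjoint. By Step~2, it has at most $2m_+/(\chi_0\rho_0h_+)$ members. For any $x\in Z$, the arc $\gamma_x^+[-\rho_0,\rho_0]$ comes within $2h_+$ of one of these arcs. By Lemma~\ref{lm:reg} and~(\ref{eq:width}), the two direction fields are $K'$-Lipschitz there and differ by $o(h_+)$. The Gronwall inequality shows that $x$ lies within $3h_+$ of $\gamma^+_{x_i}[-2\rho_0,2\rho_0]$, and that this curve is almost parallel to $\gamma_x^+$.

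We do the same in the past. A future strip and a past strip obtained from the same $x$ cross at an angle of at least $1/(4K_0)$, so their intersection has area $O(K_0h_+h_-)$. Hence $m(Z)\le\mathrm{const}\cdot m_+m_-$, with a constant independent of $N$. It remains to multiply by $\bar w$ and integrate over $c_\pm\in[0,1]$. The values $c_\pm\le C/n$ contribute $O(1/n)$.
\end{proof}

\section{On the persistence of seas.}\label{sec:pers}

\subsection{The inequality for mean shortfalls.}

Put $\bs_j=\E\,s([0,n_j])$. By superadditivity, $\bs_j$ is nondecreasing. By~(\ref{eq:glue}) and Lemma~\ref{lm:tame},
\begin{equation}\label{eq:double}
\bs_{j+1}\le B\bs_j+\nu\bar w+o(1).
\end{equation}
Here and below $o(1)$ is uniform in the indices and in $f$.

\begin{lm}\label{lm:bal}
There is $K_2\ge1$, depending only on $f_0$ and $S$, such that if $\nu\le1/K_2$, $2^i\ge32B$, $J\ge i$ and $\bs_J\le1/K_2$, then
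$$
\bs_J\le K_2\bigl(\bs_i+2^{-i}+\bs_J^2\bigr)+o(1).
$$
\end{lm}

\begin{proof}
In this proof $\lesssim$ hides only constants depending on $f_0$ and $S$. Fix $\tau\le\delta_1/(800B^2)$ with $1/\tau$ an integer, and put $\tau_1=\tau(3B)^{-26B}$. We assume that $\nu\le\tau_1$.

{\bf 1.} {\em Intermediate rates are rare.} Let $F,\tilde F:[0,2]\to[0,1]$ be smooth functions. We take $F=1$ on $[\tau_1,\delta_1/8]$, with support in $(\tau_1/2,\delta_1/4)$, and $\tilde F=1$ near $[\tau_1/2,\delta_1/4]$, with support in $(\tau_1/4,1)$. Put $\beta_j=\E F(s([0,n_j]))$. We show that
\begin{equation}\label{eq:beta}
\sum_{j\le J}\beta_j\lesssim\bs_J+o(1).
\end{equation}

Let $s$ be the rate on $[0,4n_j]$, let $s_l$, $l\in\mathbb Z/4$, be the rates on its quarters, and let $s_*\le s$ be their average. Put $Q_j=(s-s_*)+\frac14\sum(s_l-s_*)^2$ and $q_j=\E s_1^2\le2\bs_j$. Then $\E(s-s_*)=\bs_{j+2}-\bs_j$ and
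$$
\E\,\tfrac14\sum(s_l-s_*)^2=q_j-\E s_*^2\le q_j-q_{j+2}+4(\bs_{j+2}-\bs_j).
$$
Thus $\sum_{j\le J-2}\E Q_j\le14\bs_J$.

If $F(s)\neq0$, then $\sigma(0,4n_j)\le\delta_1n_j$. In this case the Taylor formula at $s$, whose linear terms average to $F'(s)(s_*-s)$, gives
$$
F(s)-\tfrac14\sum_lF(s_l)\tilde F(s_{l+2})\lesssim Q_j .
$$
We apply Lemma~\ref{lm:prod} and use $\E\tilde F(s_l)\le4\bs_J/\tau_1\le1/(2K_1)$. This yields $\beta_{j+2}-\frac12\beta_j\lesssim\E Q_j+C/n_j$. Summing over $j\le J-2$, and using $\beta_0+\beta_1\lesssim\bs_J$, we get~(\ref{eq:beta}).

{\bf 2.} {\em Enclosed points.} Call $\xi$ {\em enclosed at the scale $t$} if $\sigma(-t,0)\ge\tau t$ and $\sigma(0,t)\ge\tau t$. Put $t_0=8n_0$. Let $\Omega\subset\hat X$ consist of the points which are not tame or are enclosed at some scale in $[t_0,n_J]$. We show that
\begin{equation}\label{eq:Omega}
\hat m(\Omega)\lesssim\bs_i+\bs_J^2+o(1).
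\end{equation}

Let $\xi\in\Omega$ be tame, and let $t$ be its least scale in $[t_0,n_J]$. If $t\le4Bt_0$, then $\sigma(0,32Bn_0)\ge\tau t_0$. Such points have measure $\lesssim\bs_i$.

Let $t>4Bt_0$. Then $\xi$ is not enclosed at the scale $t'=t/(4B)$. Suppose that $\sigma(0,t')<\tau t'$; the other case is symmetric. Take $n=n_j$ with $t'/6<n\le t'/3$, so that $12Bn\le t<24Bn$. Since $\sigma$ is $3$-Lipschitz, there are $t_1<0<t_2$ in $\tau n\mathbb Z\cap[-25Bn,25Bn]$ such that $\sigma(t_1,0)$ and $\sigma(0,t_2)$ lie in $[\tau t,2\tau t]$. Then $t_2>t'$, and~(\ref{eq:glue}) gives
$$
\sigma(t_1,t_2)\le4B\tau t+\nu n\le\frac{\delta_1n}8,\qquad\sigma(t',t_2)\ge\frac{\tau t-\nu n}B-\tau t'\ge6\tau n .
$$

Cover $[t_1,0]$ by consecutive intervals of length $n$ starting at $t_1$, and $[t',t_2]$ by such intervals ending at $t_2$. The former lie in $[t_1,n]$ and the latter in $[2n,t_2]$. If all intervals of one of these families had $s\le\tau_1$, repeated use of~(\ref{eq:glue}) would bound the shortfall of their union by $(3B)^{26B}\tau_1n=\tau n$, which is false. So each family contains an interval with $\tau_1\le s\le\delta_1/8$, and there $F(s)=1$.

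For a given $j$, the number of possible positions of these two intervals is $\lesssim1$. By Lemma~\ref{lm:prod}, the points under consideration have measure $\lesssim\sum_{j\le J}(\beta_j^2+C/n_j)$. Now~(\ref{eq:Omega}) follows from~(\ref{eq:beta}) and Lemma~\ref{lm:tame}.

{\bf 3.} {\em Slow intervals.} Call an open interval $I=(t_1,t_2)\subset[0,n_J]$ {\em slow} if $t=|I|\ge t_0$ and $s(I)>1/100$. We claim that during a slow interval the orbit spends a time of at least $t/(400B^2)$ in $\Omega$.

This is clear if no point of the orbit segment is tame. Otherwise~(\ref{eq:glue}) holds inside $I$ with an error of at most $\nu t$. Let $u_1$ be the first time with $\sigma(t_1,u_1)=\tau t$, and $u_2$ the last time with $\sigma(u_2,t_2)=\tau t$. At the times in $[u_1,u_2]$ the point is enclosed at the scale $t$. Two applications of~(\ref{eq:glue}) give
$$
t/100<\sigma(I)\le2B^2\bigl(\tau t+\max(u_2-u_1,0)\bigr)+(B+1)\nu t,
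$$
and the claim follows. Let $U$ be the union of the slow intervals. Using again a subcover of multiplicity two, we obtain $\E|U|\le800B^2n_J\,\hat m(\Omega)$.

{\bf 4.} {\em The total loss.} Bisect $[0,n_J]$ repeatedly, down to intervals of length $n_i$. Then $\sigma(0,n_J)$ is the sum of the shortfalls of the final intervals and of the losses at the midpoints of the bisected ones. By Lemma~\ref{lm:junction}, the loss at a midpoint outside $U$ is at most $2t_0$.

Consider a component of $U$ of length $l$. It contains at most one midpoint of a bisected interval longer than $2l$. By Lemma~\ref{lm:junction} with $R=l$, the loss there is at most $2l$. The other bisected intervals with midpoints in this component lie in an interval of length $3l$. By superadditivity, the sum of their losses is at most $6l$. Therefore
$$
\bs_J\le\bs_i+2\bar w\,t_0/n_i+8\,\E|U|/n_J .
$$
Together with Step~3 and~(\ref{eq:Omega}), this proves the lemma.
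\end{proof}

\subsection{The proof of Theorem~\ref{th:pers}.}\label{sec:end}

Take $\eta>0$ with $16B^2K_2\eta\le1$. Then take $\nu\le\min(1/K_2,\eta/\bar w)$, and $i$ with $2^i\ge32B$ and $K_22^{-i}\le\eta/4$. These choices do not depend on $\eta'$.

{\bf 1.} {\em The initial scales.} For $W_j\le\ell/2+\bar w$, the orbits of a point under $f$ and $f_0$ stay within $C\eps e^{W_j}$ of each other. Denote by $\sigma^0$ the shortfall of $f_0$. If $\sigma^0(0,\ell/2)\le\ell/4$, then~(\ref{eq:crude}) gives $\sigma(0,\ell/2)\le\sigma^0(0,\ell/2)+C$. Hence $\sigma(0,\ell/2)\le4\sigma^0(0,\ell/2)+C$ in all cases. By the ergodic theorems for $f_0$ and the choice of $V$, $N$ and $b$,
$$
\E\,s([0,\ell/2])\le4\int_S(w-\chi+bw)\,dm+2\int_{X\setminus S}w\,dm+o(1)\le12\bar w\eta'+o(1).
$$
This is the only place where we use that $S$ is isolated.

To pass to the scale $n_i$ we use the avalanche principle~\cite[Proposition 2.2]{GS}. Let $A_1,\dots,A_k\in SL(2,\mathbb R)$ satisfy $\|A_j\|\ge\mu>k$ and $\|A_{j+1}\|\|A_j\|<\mu^{1/2}\|A_{j+1}A_j\|$. Then
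$$
\log\|A_k\cdots A_1\|=\sum_{j=1}^{k-1}\log\|A_{j+1}A_j\|-\sum_{j=2}^{k-1}\log\|A_j\|+O(k/\mu).
$$
Cut $[0,n_i]$ into $k=4n_i/\ell$ blocks of length $\ell/4$; the number $k$ depends only on $i$ and $\nu$. Let $\Sigma$ be the sum of the shortfalls of all pairs of adjacent blocks. If $\Sigma\le\ell/20$, the principle applies with $\mu=e^{\ell/5}$ and gives $\sigma(0,n_i)\le\Sigma+1$. Otherwise $\sigma(0,n_i)\le2n_i\le10k\Sigma$. Thus $\bs_i\le240k\bar w\eta'+o(1)$. We fix $\eta'\le\eta$ so small that $K_2\bs_i\le\eta/4$ for large $\ell$.

{\bf 2.} {\em All scales.} Let $J>i$ and $\bs_{J-1}\le\eta$. Then $\bs_J\le2B\eta$ by~(\ref{eq:double}), and Lemma~\ref{lm:bal} gives $\bs_J\le3\eta/4+o(1)\le\eta$. So, for large $\ell$, we have $\bs_J\le\eta$ for all $J$. Apply~(\ref{eq:cover}) to $[0,n_J]$, integrate, and let $J\to\infty$. We find that, outside a subset of $\hat X$ of measure $400\eta$,
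$$
\sigma(-t,t)\le t/100\qquad\text{for all }t>0 .
$$
Recall that $m(S\setminus X)<\eta$ and $m(S\cap\{w<\chi_0\})<\eta/\chi_0$. Hence all points $x\in S$, except for a set of area $(1+401/\chi_0)\eta$, satisfy
\begin{equation}\label{eq:final}
C^{-1}e^{0.99|W_j|}\le\|Df^j(x)\|\le Ce^{|W_j|},\qquad j\in\mathbb Z .
\end{equation}

{\bf 3.} {\em The relation to the saddles.} A point satisfying~(\ref{eq:final}) has a positive exponent. It is $(K,n)$-regular for all $n$ in both directions, with $K$ independent of $\ell$. Letting $n\to\infty$ in Lemma~\ref{lm:reg}, we obtain arcs of $W^s(x)$ and $W^u(x)$ with uniform size and uniformly Lipschitz tangents. The convergence of $e_n$ is uniform as well. So, for a fixed Oseledets point $x$ of $f_0$, the tangents of these arcs at $x$ tend to the Oseledets directions of $f_0$ as $\ell\to\infty$.

By P2, for almost every $x\in S(O_i,f_0)$ there are compact arcs of $W^u(O_i)$ and $W^s(O_i)$ which cross all such curves transversely once $\ell\ge\ell(x)$. These arcs depend continuously on the map. Thus~(\ref{eq:final}) and $\ell\ge\ell(x)$ imply $x\in S(O_i,f)$. Taking first $\eta$ small and then $\ell$ large, we obtain the theorem, with $f_1$ from Lemma~\ref{lm:pert}. \qed

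\section{Seas near a homoclinic tangency.}\label{sec:tang}

\subsection{Stochastic islands.}

A {\em link} is a smooth embedded circle consisting of two saddle points $P$, $Q$ and two arcs of $W^u(P)\cap W^s(Q)$. On each side of a link there are a branch $\Gamma^s$ of $W^s(P)$ and a branch $\Gamma^u$ of $W^u(Q)$. We use the following results of Berger and Turaev~\cite[Propositions 2.1, 2.2, 2.5 and Section 3]{BT}; see also the account in~\cite{Ar}.

\begin{itemize}
\item[{\bf I1.}] There is an area-preserving $C^\infty$ diffeomorphism $\mathring F$ of a disc in the $(u,v)$-plane with an invariant domain $\mathcal I$, the {\em island}, bounded by an outer link $L_0$ and three inner links $L_1,L_2,L_3$, with fixed points $P_i,Q_i$. On $\mathcal I$ the map is smoothly conjugate to the quotient by $\pm\mathrm{id}$ of a linear Anosov map with four fixed points removed, and the links replace these points. In particular, $\Gamma^s$ and $\Gamma^u$ intersect transversely on the island side of each link.
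\item[{\bf I2.}] Let an APM $F$ be $C^2$-close to $\mathring F$, and let the continuations of $P_i,Q_i$ form links $C^2$-close to $L_i$. Then these links bound an island on which $F$ is transitive and has a positive exponent at every point.
\item[{\bf I3.}] Let $r\ge2$. For every APM $F$ which is $C^{r+8}$-close to $\mathring F$ there is a $C^r$-small function $\psi$ such that $S_\psi\circ F$ has links $C^r$-close to $L_i$. Here $S_\psi(u,v)=(u,v+\psi(u))$.
\item[{\bf I4.}] A $C^r$ APM of $M$ with an island bounded by links is a $C^r$-limit of $C^\infty$ APMs for which the links persist.
\end{itemize}

If $F$ is defined on a disc containing $\bar{\mathcal I}$, then in I2 and I3 closeness is needed only near $\bar{\mathcal I}$. Indeed, $\mathring F^{-1}\circ F$ is exact there, and its generating function can be cut off.

\subsection{The rescaling lemma.}

First return maps near a tangency are close to H\'enon-like maps; see~\cite{DGG} for the quadratic case and~\cite{GTS,BT} for degenerate ones. We follow the latter papers, but we have to keep track of the manifolds of $O$.

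\begin{lm}\label{lm:resc}
Let $f_0$ satisfy {\bf A} and {\bf B}. Arbitrarily close to $f_0$ there is $f_*\in\D$ such that an iterate of $f_*$ has, in some chart with constant Jacobian, an island as in {\rm I2}, and

{\rm 1)} on each side of each link, $\Gamma^s$ and $\Gamma^u$ have a transverse intersection;

{\rm 2)} $W^u(O)\cap W^s(P_0)\neq\emptyset$ and $W^u(Q_0)\cap W^s(O)\neq\emptyset$ for all maps close to $f_*$.
\end{lm}

\begin{proof}
It suffices to find $f_*$ which is $C^r$-close to $f_0$, for a given large $r$.

{\bf 1.} {\em The model.} After a homothety, the disc of I1 lies in the open square $\mathcal K=\{|u|,|v|<1\}$. Extend $\mathring F$ to an APM of the plane. We claim that there is an APM $F$ of the plane, equal to $\mathring F$ near $\bar{\mathcal I}$, with the following properties. Property 1) holds, by means of orbits lying in $\mathcal K$. The manifold $W^u(Q_0)$ passes through $(0,2)$ with a vertical tangent, and $W^s(P_0)$ passes through $(2,0)$ with a horizontal tangent. The preimages of the first point and the images of the second lie in $\mathcal K$.

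To construct $F$, take in each component of the complement of $\bar{\mathcal I}$ points $z_i^u\in\Gamma^u$ and $z_i^s\in\Gamma^s$ close to $Q_i$ and $P_i$. In the outer component take two more such points $z^u$, $z^s$, on other orbits. Put $F=\Xi\circ\mathring F$. Here $\Xi$ is an APM equal to the identity near $\bar{\mathcal I}$, near the preimages of $z_i^u,z^u$, and near the images of $z_i^s,z^s$. We require that
$$
\Xi(z_i^u)=z_i^s,\qquad\Xi(z^u)=(0,2),\qquad\Xi(\mathring F(2,0))=z^s,
$$
with suitable derivatives at these points. Such a map exists, since the compactly supported APMs of a connected open set act transitively on finite collections of distinct points with tangent lines.

By Turaev's theorem~\cite{T}, any APM of the plane is approximated on compact sets, in $C^{r+8}$, by compositions $h_n\circ\dots\circ h_1$ of maps $h_i(u,v)=(v,-u+\psi_i(v))$. Fix such an approximation of $F$. We may assume that $n\ge3$ is odd, because the map $(u,v)\mapsto(v,-u-v)$ has order three.

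{\bf 2.} {\em The first return map.} By~\cite{GTS}, an arbitrarily small perturbation of $f_0$ in $\D$ has homoclinic tangencies to $O$ of arbitrarily high order. A further $C^r$-small local perturbation makes $W^u(O)$ and $W^s(O)$ coincide along an arc. Call the resulting map $f$.

Near a point of $O$ there are $C^\infty$ symplectic coordinates~\cite{St,BLW} in which the local map $T_0$, a suitable power of $f$, has the normal form
$$
\bar x=\mathcal B(xy)\,x,\qquad\bar y=y/\mathcal B(xy),\qquad0<\lambda=\mathcal B(0)<1 .
$$
The global map $T_1=f^q$ satisfies $T_1(0,y)=(\beta(y),0)$ for $y$ in a short interval $J$. Let $\Psi$ be a smooth function with zero integral, supported inside $\beta(J)$. Compose $f$ with a Hamiltonian map which is supported near $\beta(J)\times\{0\}$ and equals $(x,y)\mapsto(x,y+\lambda^k\Psi(x))$ for small $y$. For fixed $\Psi$, this perturbation tends to zero as $k\to\infty$.

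Put $y=\lambda^kY$. We have $T_0^k(x,\lambda^kY)=(\lambda^kx(1+o(1)),Y(1+o(1)))$ with all derivatives. So the single-round return map converges in $C^\infty$ to
$$
\bar x=\beta(Y),\qquad\bar Y=-x/\beta'(Y)+\Psi(\bar x).
$$
For every large $k$, the line $Y=0$ lies in $W^s(O)$, and the graph $Y=\Psi(x)$ lies in $W^u(O)$.

{\bf 3.} {\em The rescaling.} Take distinct points $y_1,\dots,y_n$ inside $J$, and put $x_{i+1}=\beta(y_i)$, with indices modulo $n$. As $n$ is odd, there are $c_i>0$ with $|\beta'(y_i)|c_ic_{i+1}=1$. For a small $\mu$, introduce near $(x_i,y_i)$ the coordinates
$$
x=x_i+\mathrm{sign}(\beta')\,\mu u/c_i,\qquad Y=y_i+\mu c_iv .
$$
For $v$ in a large fixed interval put
$$
\Psi(\beta(Y))=x_i/\beta'(Y)+y_{i+1}+\mu c_{i+1}\psi_i(v).
$$
Then the limit map from the $i$-th chart to the next one is $h_i+O(\mu)$. Fix $\mu$ small. For large $k$ the $n$-round return map $F_k$ in the first chart is close to $F$. In particular, for a fixed small $c$, an arc of $W^u(Q_0)$ crosses the strip $|v-2|\le c$, and an arc of $W^s(P_0)$ crosses the strip $|u-2|\le c$.

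The orbit segments which define the island, the intersections in 1) and these two arcs all start at $|v|<1$ and end at $|u|<1$. So we may change $\Psi$ freely on the two intervals which correspond to $|v-2|\le c$ in the first round and to $|u-2|\le c$ at the end of the last round. We give $\Psi$ large values of both signs on each of them. Then the image of the first arc crosses the line $Y=0$, and the second arc crosses the graph of $\Psi$. This gives~2).

Finally, apply I3 to $F_k$. Cut off the small function $\psi$ outside $|u|\le3/2$, and add the corresponding function to $\Psi$ near $x_1$. The integral of $\Psi$ is corrected on an unused interval. This replaces $F_k$ by exactly $S_\psi\circ F_k$, and it preserves 1) and 2). The total perturbation of $f$ is $O(\lambda^k)$ in $C^r$. It remains to apply~I4.
\end{proof}

\subsection{The seas adjacent to the links.}

Let $L$ be the union of the $f_*$-orbits of the four links. It consists of finitely many disjoint circles, each lying in a disc with symplectic coordinates. Let $\mathcal L$ be the set of maps in a small open neighbourhood of $f_*$ which coincide with $f_*$ on $L$. This is a Baire space, and the conclusions of Lemma~\ref{lm:resc} hold for all its members. A generic $f\in\mathcal L$ has two further properties.
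\begin{itemize}
\item[(i)] All intersections outside $L$ of stable and unstable manifolds of saddles are transverse.
\item[(ii)] For each saddle $O'$, the closure of $W^s(O')\cup W^u(O')$, as a function on $\mathcal L$, is continuous at $f$ in the Hausdorff metric.
\end{itemize}
Property (i) follows from the Kupka--Smale argument~\cite{R}, whose perturbations are supported near the intersection points. Property (ii) holds generically because this function is lower semicontinuous.

\begin{lm}\label{lm:isol}
Let $f\in\mathcal L$ satisfy {\rm(i)} and {\rm(ii)}. Then only finitely many seas have a support which meets $L$, and their union $S$ is isolated. One of them is the sea of a saddle $O_1$ such that $W^u(O_1)$ meets $W^s(P_0)$ transversely and $W^s(O_1)$ meets $W^u(Q_0)$ transversely.
\end{lm}

\begin{proof}
{\bf 1.} Fix a link and one of its sides. We apply the $\lambda$-lemma at $P$ and then at $Q$. The images of an arc transverse to $\Gamma^s$ follow both connections from $P$ to $Q$, and then follow $\Gamma^u$ on both of its sides, as closely and as far as we wish. Hence they meet any given arc transverse to $\Gamma^u$.

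By property 1) of Lemma~\ref{lm:resc}, this applies to an arc of $\Gamma^u$ and a short arc of $\Gamma^s$ crossing $\Gamma^u$ near $Q$. We obtain closed curves in $\Gamma^s\cup\Gamma^u$ which cut off arbitrarily thin one-sided neighbourhoods of the link.

Suppose that the sea of $O'$ accumulates on the link from this side. By P3, the saddle $O'$ does not lie on $L$, and $W^u(O')$ enters these neighbourhoods from outside. It cannot meet $L$ or $\Gamma^u$, so it meets $\Gamma^s$. Similarly, $W^s(O')$ meets $\Gamma^u$. These intersections are transverse by (i). By the first paragraph and (i), any two such saddles are homoclinically related. So at most eight seas have a support which meets $L$.

{\bf 2.} An iterate of a quadrilateral $R$ of $O'$ has the same area as $R$, and its boundary lies in the manifolds of $O'$. Therefore
\begin{equation}\label{eq:quad}
\mathrm{dist}\bigl(x,\,W^s(O')\cup W^u(O')\bigr)\le\mathrm{const}\sqrt{m(R)}\qquad\text{for all }x\in f^n(R),\ n\in\mathbb Z .
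\end{equation}
By I2 and P1, the island meets in positive area the sea of some saddle $O_1$. By transitivity, every quadrilateral of $O_1$ in the island has iterates in the island arbitrarily close to $L_0$. By~(\ref{eq:quad}) and P3, the sea accumulates on $L_0$. Step~1 now gives the last assertion of the lemma.

{\bf 3.} Let $\eta>0$. Choose finitely many seas, of saddles $O'_j$, which fill $\mathcal P(f)\setminus S$ up to area $\eta/2$. Their supports are at a distance greater than some $3\kappa>0$ from $L$. Let $U$ be the $\kappa$-neighbourhood of $L$.

Take any $f'\in\D$ close to $f$. Cutting off the generating function of $f^{-1}\circ f'$ near each circle of $L$, we get a map $f''\in\mathcal L$, close to $f$ and equal to $f'$ outside $U$. By (ii), the manifolds of $O'_j$ for $f''$ stay at a distance greater than $2\kappa$ from $L$. Hence they are also the manifolds of $O'_j$ for $f'$.

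By P2, there is a compact set $Y\subset\mathcal P(f)\setminus S$ which fills this set up to area less than $\eta$ and is covered by the interiors of finitely many small quadrilaterals of the saddles $O'_j$. These quadrilaterals persist for $f'$. By~(\ref{eq:quad}) for $f'$, the $f'$-orbit of $Y$ does not meet $U$.

On the other hand, almost every point of $S$ visits $U$ under $f$, by ergodicity. So there is an open set $V$ with $m(S\setminus V)<\eta$ whose points all visit $U$ under every $f'$ close to $f$. The $f'$-orbit of $V$ is then disjoint from $Y$.
\end{proof}

\subsection{The proof of Theorem~\ref{th:main}.}

Take $f_*$ from Lemma~\ref{lm:resc} in the given neighbourhood of $f_0$, and take a generic $f\in\mathcal L$ in the same neighbourhood. By (i), the intersections in property 2) of Lemma~\ref{lm:resc} are transverse. Apply Theorem~\ref{th:pers} to $f$, the set $S$ of Lemma~\ref{lm:isol} and the set $L$. We get a map $f_1$, close to $f$ and equal to $f$ near $L$, and a neighbourhood $\mathcal V$ of $f_1$ in which $O_1$ has a sea.

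If $f_1$ is close enough to $f$ and $\mathcal V$ is small, then throughout $\mathcal V$ the manifolds $W^u(O)$ and $W^u(O_1)$ meet $W^s(P_0)$ transversely, and $W^u(Q_0)$ meets $W^s(O)$ and $W^s(O_1)$ transversely.

The map $f_1$ still has the link $L_0$. An arbitrarily small local perturbation splits it so that $W^u(P_0)$ meets $W^s(Q_0)$ transversely. Hence $O$ and $O_1$ are homoclinically related on a nonempty open subset of $\mathcal V$. There the sea of $O_1$ is the sea of $O$, by P1. The remaining assertions follow from P1 and P3. \qed

\section{The proof of Lemma~\ref{lm:pert}.}\label{sec:pert}

We return to the setting of Section~\ref{sec:est}. In this section $C$ may depend on $C_0$, and vectors are measured in Darboux charts.

\subsection{A random Hamiltonian.}

Take a maximal $\rho/2$-separated set of points $z\in M$. Let $\{\psi_z\}$ be a partition of unity, with $\psi_z$ supported in the open $\rho$-ball about $z$ and $D^l\psi_z=O(\rho^{-l})$. For each $z$ with $b(z)\le2/3$ consider, in a chart, the six {\em elementary functions}
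$$
\rho^2\,\psi_z(x)\,\bigl((x-z)/\rho\bigr)^{\mathbf k},\qquad\mathbf k\in\mathbb Z_+^2,\quad|\mathbf k|\le2 .
$$
Put $H=\eps\sum\zeta_hh$, where $h$ runs over the elementary functions and the $\zeta_h$ are independent and uniformly distributed in $[-1,1]$. The support and the derivatives of $H$ are as required. In particular, $DH=O(\eps\rho)$, so the Hessian $D^2H=O(\eps)$ does not depend on the chart up to $O(\eps\rho)$.

\subsection{The variation of contracting directions.}

Let $f$ be $\eps^2$-close to $f_0\circ\varphi_H$. Let $v'$ be the normalization of a forward contracting vector of $f$ at $y'$, and let $\mathrm{dist}(y,y')\le C\eps^2$. Put $y_j=f_0^jy$, $y'_j=f^jy'$ and $v'_j=Df^jv'$. Here $W_j$ refers to the orbit $y_j$, and $n$ is the last index with $W_n\le0.6\ell$.

By induction, $\mathrm{dist}(y_j,y_j')\le C\eps\rho e^{W_j}$ for $j\le n$. So the times and the integrals of $b$ along the two orbits differ by $o(1)$. Moreover,
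\begin{equation}\label{eq:step}
Df(y'_j)=Df_0(y_j)\bigl(\mathrm{Id}+\mathbb J D^2H(y_j)+O(\eps\rho e^{W_j})\bigr),
\end{equation}
where $\omega(v,\mathbb Jv')=\langle v,v'\rangle$. By~(\ref{eq:crude}), the derivatives of the $j$-th iterates differ by $O(\eps e^{2W_j})$. Since $\|Df^j(y')\|\ge1/|v'_j|$, we obtain for the $f_0$-orbit
\begin{equation}\label{eq:fast}
\|Df_0^j(y)\|\ge C^{-1}e^{0.99W_j},\qquad\int_0^{W_j}b\le\frac{W_j}{100}+C\qquad(j\le n).
\end{equation}

For any $y$ satisfying~(\ref{eq:fast}), let $e^+(y)$ be the most contracted direction of $Df_0^n(y)$. As in Lemma~\ref{lm:reg}, the vectors $v_j=Df_0^je^+$ satisfy $|v_j|\le Ce^{-0.98W_j}$. Define the linear form
$$
\mathcal M_y^+(H)=\sum_{0\le j<n}D^2H(y_j)(v_j,v_j).
$$
By~(\ref{eq:step}),
$$
\omega(v_{j+1},v'_{j+1})-\omega(v_j,v'_j)=D^2H(y_j)(v_j,v'_j)+O(\eps\rho e^{-0.97W_j}),
$$
and $\omega(v_n,v'_n)=O(\eps^{1.18})$. Summation gives $\omega(e^+,v')=O(\eps)$, and we choose the sign of $e^+$ so that $v'=e^++O(\eps)$. Then $|v'_j-v_j|\le C\min(\eps e^{2W_j},e^{-0.98W_j})$, whence $\sum|v_j||v'_j-v_j|=O(\eps^{1/2})$. Summing once more, we get
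\begin{equation}\label{eq:varplus}
\omega(e^+,v')=-\mathcal M_y^+(H)+O(\eps\rho).
\end{equation}
In the past we define $e^-$ and $\mathcal M_y^-$ in the same way, with the sum over $j<0$. The same identity gives, for a normalized backward contracting vector $v'$,
\begin{equation}\label{eq:varminus}
\omega(e^-,v')=\mathcal M_y^-(H)+O(\eps\rho).
\end{equation}

\subsection{Reduction to finitely many tests.}

A ball of radius $R$ in $C^d[-1,1]$ has an $\eps^2$-net, in the $C^1$-norm, with at most $\exp\bigl(C(R/\eps^2)^{1/(d-1)}\bigr)$ elements~\cite{KT}. Hence there is a finite set $\mathcal N$ of tests, $\eps^2$-dense in the $C^1$-norm among all tests, such that
\begin{equation}\label{eq:net}
\log\#\mathcal N\le C\eps^{-3/(d-1)}=o(\rho^{-0.02}).
\end{equation}

Fix a test $(\gamma^-,\gamma^+,\Theta)\in\mathcal N$. Call $s$ {\em eligible} if $\gamma^+(s)$ satisfies~(\ref{eq:fast}), $\gamma^-(s)$ satisfies its backward analogue, $\|\Theta(s)\|\le C$, and $|\omega(\dot\gamma^+(s),e^+)|\ge\rho/C$. For such $s$ put
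$$
c_s=|\omega(e^+,\Theta(s)e^-)|,\qquad\kappa=|\Theta(s)e^-|,\qquad\mathcal M_s=\kappa\,\mathcal M^+_{\gamma^+(s)}+\kappa^{-1}\mathcal M^-_{\gamma^-(s)} .
$$
None of these objects depends on $H$. Define
$$
E(H)=\bigl\{s\text{ eligible}:\ \bigl|\,|\mathcal M_s(H)|-c_s\bigr|\le C\eps\rho\bigr\}.
$$

Suppose that $s$ is within $\eps^2$ of a parameter which is matching, for $f$, in a test $\eps^2$-close to ours. Then $s\in E(H)$. Indeed, $s$ is eligible by the previous subsection. The two contracting directions are $e^\pm+\theta^\pm\mathbb Je^\pm+O(\eps^2)$, with $\theta^\pm=O(\eps)$ given by~(\ref{eq:varplus}) and~(\ref{eq:varminus}). The map $\Theta(s)$ takes the direction with the sign $-$ to the one with the sign $+$, up to $O(\eps^2/\rho)$. Since $\det\Theta=1$, this means that
$$
c_s=|\kappa\theta^+-\kappa^{-1}\theta^-|+O(\eps^2/\rho)=|\mathcal M_s(H)|+O(\eps\rho).
$$

By~(\ref{eq:net}), the lemma will follow once we prove, for each test in $\mathcal N$, that
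\begin{equation}\label{eq:prob}
\mathrm{Prob}\bigl\{|E(H)|\ge\rho^{0.04}\bigr\}\le e^{-k},\qquad k=\lfloor\rho^{-0.02}\rfloor .
\end{equation}

\subsection{The probability estimate.}

We have $\mathcal M_s(h)=\sum_{y\in Y_s}D^2h(y)(v_y,v_y)$, where $Y_s$ is a list of at most $C\ell$ points and the $v_y$ are vectors. The past and the future enter this sum {\em with the same sign}. This is why returns of the orbits to the same place cannot cancel the effect of the perturbation.

By~(\ref{eq:fast}), for each eligible $s$ there is an index $j=j(s)$ such that
$$
\rho^{-0.1}\le e^{W_j}\le\rho^{-0.12},\qquad b(y(s))\le1/2,\qquad\text{where }y(s)=f_0^j(\gamma^+(s)).
$$
The vector at this point satisfies $|v_{y(s)}|^2\ge\rho^{0.24}/C$.

{\bf 1.} {\em There is an elementary function $h_s$, supported within $\ell^2\rho$ of $y(s)$, with $|\mathcal M_s(h_s)|\ge\rho^{1/4}$.}

Let $Y'$ consist of the points of $Y_s$ which can be joined to $y(s)$ by a chain in $Y_s$ with steps at most $2\rho$. Its diameter is $O(\ell\rho)$. Put $q(x)=|x-y(s)|^2$ in a chart, and let $q_z$ be the Taylor polynomial of degree two of $q$ at $z$, in the chart of $z$. Consider $h=\sum\psi_zq_z$, the sum being over those $z$ whose $\rho$-ball meets $Y'$.

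The function $h$ vanishes near $Y_s\setminus Y'$. At the points of $Y'$ its Hessian equals $D^2q+O(\rho)$ and is uniformly positive definite. Hence $\mathcal M_s(h)\ge\rho^{0.24}/C$. But $h$ is a combination of $O(\ell)$ elementary functions with coefficients $O(\ell^2)$. One of them is the required $h_s$.

{\bf 2.} {\em If a set $Y$ has at most $Ck\ell$ points, then the eligible $s$ with $\mathrm{dist}(y(s),Y)\le\ell^2\rho$ have total length at most $\rho^{0.06}$.}

Cut $[-1,1]$ into pieces of length about $\rho^{0.01}$. Fix one of the $O(\ell)$ values of $j$, and a piece containing an eligible $s$ with $j(s)=j$. By the invariance of $\omega$, the curve $f_0^j\circ\gamma^+$ has at $s$ a speed of at least
$$
\rho/(C|v_j|)\ge\rho e^{0.98W_j}/C\ge\rho^{0.902}/C .
$$
The curves $f_0^i\circ\gamma^+$, $i\le j$, have lengths $O(\rho e^{W_i})$, so the second derivative of $f_0^j\circ\gamma^+$ is $O(\rho e^{W_j})$. As $\rho^{0.01}e^{0.02W_j}=o(1)$, the velocity is almost constant on the piece. So the parameters of this piece which are mapped into a given ball of radius $\ell^2\rho$ have length $O(\ell^2\rho^{0.098})$. Summing over the pieces, over $j$ and over $Y$, we get $O(\ell^4\rho^{0.068})\le\rho^{0.06}$.

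{\bf 3.} Call a $k$-tuple $(s_1,\dots,s_k)$ of eligible parameters {\em free} if, for each $i$, the function $h_{s_i}$ vanishes near $Y_{s_1}\cup\dots\cup Y_{s_{i-1}}$. Then $\mathcal M_{s_1}(H),\dots,\mathcal M_{s_{i-1}}(H)$ do not depend on the coefficient of $h_{s_i}$. Given all the other coefficients, the event $s_i\in E(H)$ has probability at most $C\rho^{3/4}$, by Step~1. Integrating these coefficients in the order $i=k,\dots,1$, we see that a free tuple lies in $E(H)^k$ with probability at most $(C\rho^{3/4})^k$.

On the other hand, if $|E(H)|\ge\rho^{0.04}$, then by Step~2 the free tuples in $E(H)^k$ have measure at least $(\rho^{0.04}-\rho^{0.06})^k$. By the Fubini theorem and the Markov inequality, this event has probability at most $(C\rho^{0.7})^k\le e^{-k}$. This proves~(\ref{eq:prob}) and the lemma. \qed

\begin{thebibliography}{99}

\bibitem{Ar} M.-C. Arnaud, Berger and Turaev's proof of Herman's conjecture of positive entropy (in French), arXiv:2003.09329.

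\bibitem{BLW} A. Banyaga, R. de la Llave, C.E. Wayne, Cohomology equations near hyperbolic points and geometric versions of Sternberg linearization theorem, {\em J. Geom. Anal.} 6 (1996).

\bibitem{BC} M. Benedicks, L. Carleson, The dynamics of the H\'enon map, {\em Ann. of Math.} 133 (1991).

\bibitem{BT} P. Berger, D. Turaev, On Herman's positive entropy conjecture, {\em Adv. Math.} 349 (2019). We use the numbering of arXiv:1704.02473.

\bibitem{B} J. Bochi, Ergodic optimization of Birkhoff averages and Lyapunov exponents, {\em Proc. ICM 2018}.

\bibitem{BCS} J. Buzzi, S. Crovisier, O. Sarig, Measures of maximal entropy for surface diffeomorphisms, {\em Ann. of Math.} 195 (2022).

\bibitem{DGG} A. Delshams, M. Gonchenko, S. Gonchenko, On dynamics and bifurcations of area-preserving maps with homoclinic tangencies, {\em Nonlinearity} 28 (2015); arXiv:1407.5473.

\bibitem{DN} T. Downarowicz, S. Newhouse, Symbolic extensions and smooth dynamical systems, {\em Invent. Math.} 160 (2005).

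\bibitem{D99} P. Duarte, Abundance of elliptic isles at conservative bifurcations, {\em Dynam. Stability Systems} 14 (1999).

\bibitem{D08} P. Duarte, Elliptic isles in families of area-preserving maps, {\em Ergodic Theory Dynam. Systems} 28 (2008).

\bibitem{GS} M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, {\em Ann. of Math.} 154 (2001).

\bibitem{GTS} S. Gonchenko, D. Turaev, L. Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps, {\em Nonlinearity} 20 (2007).

\bibitem{G} A. Gorodetski, On stochastic sea of the standard map, {\em Comm. Math. Phys.} 309 (2012).

\bibitem{GK} A. Gorodetski, V. Kaloshin, On the Hausdorff dimension of oscillatory motions in three-body problems, arXiv:2610.25750.

\bibitem{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, {\em Publ. Math. IH\'ES} 51 (1980).

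\bibitem{KT} A.N. Kolmogorov, V.M. Tikhomirov, $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces, {\em Uspekhi Mat. Nauk} 14 (1959).

\bibitem{LY} F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms. I, {\em Ann. of Math.} 122 (1985).

\bibitem{MV} L. Mora, M. Viana, Abundance of strange attractors, {\em Acta Math.} 171 (1993).

\bibitem{N77} S. Newhouse, Quasi-elliptic periodic points in conservative dynamical systems, {\em Amer. J. Math.} 99 (1977).

\bibitem{N79} S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, {\em Publ. Math. IH\'ES} 50 (1979).

\bibitem{OAI} OpenAI, Positive metric entropy for the standard map at large parameters, preprint, September 2026, github.com/openai/math.

\bibitem{P} Ya.B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, {\em Russian Math. Surveys} 32 (1977).

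\bibitem{R} R.C. Robinson, Generic properties of conservative systems. I, II, {\em Amer. J. Math.} 92 (1970).

\bibitem{RRTU1} F. Rodriguez Hertz, M.A. Rodriguez Hertz, A. Tahzibi, R. Ures, New criteria for ergodicity and nonuniform hyperbolicity, {\em Duke Math. J.} 160 (2011).

\bibitem{RRTU2} F. Rodriguez Hertz, M.A. Rodriguez Hertz, A. Tahzibi, R. Ures, Uniqueness of SRB measures for transitive diffeomorphisms on surfaces, {\em Comm. Math. Phys.} 306 (2011).

\bibitem{S} S. Slijep\v cevi\'c, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361.

\bibitem{St} S. Sternberg, The structure of local homeomorphisms. III, {\em Amer. J. Math.} 81 (1959).

\bibitem{Ts} M. Tsujii, Exponential mixing for generic volume-preserving Anosov flows in dimension three, {\em J. Math. Soc. Japan} 70 (2018).

\bibitem{T} D. Turaev, Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps, {\em Nonlinearity} 16 (2003).

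\end{thebibliography}

\end{document}
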